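\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\phi\varphi
\renewcommand\epsilon\varepsilon
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tT}{\widetilde{T}_2}
\newcommand{\tn}{\widetilde{\nabla}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{The}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Rem}[equation]{Remark}

\title{Talagrand's transport inequalities from the spectrum alone}
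\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If the $k$-th distinct positive eigenvalue of a symmetric diffusion is at least $\gamma k$, then its invariant measure satisfies Talagrand's quadratic transport inequality with constant $16/\gamma$. Nothing is assumed on the dimension, the curvature or the multiplicities. Linear growth cannot be replaced by a smaller power, and the hypothesis gives no control on the log-Sobolev constant. The same condition yields weak transport inequalities on graphs, even for operators that are not Markov generators. As a main application, the measurement outcomes of a shallow quantum circuit, or of the unique ground state of any local commuting projector Hamiltonian, satisfy Marton's inequality and Talagrand's convex distance inequality with dimension-free constants.
\end{abstract}
key words: Hamilton-Jacobi equations; Weak transport-entropy inequalities; Eigenvalues; Convex distance

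\section{Introduction}

On a complete connected Riemannian manifold $M$, the Hopf-Lax semigroup
\[
Q_tf(x)=\inf_{y\in M}\Big\{f(y)+\frac{d(x,y)^2}{2t}\Big\}
\]
solves the equation $\partial_tv+\frac12|\nabla v|^2=0$. By duality it also governs Talagrand's inequality \cite{T96},
\begin{equation}\label{T2}
W_2^2(\nu,\mu)\leq c\,H(\nu|\mu)\qquad\text{for all probability measures }\nu,
\end{equation}
where $W_2$ is the quadratic Wasserstein distance and $H$ the relative entropy. Inequality \eqref{T2} is equivalent to dimension-free Gaussian concentration \cite{Goz}. In high dimension it is usually deduced from a log-Sobolev inequality, through the theorem of Otto and Villani \cite{OV}, which Bobkov, Gentil and Ledoux \cite{BGL} reproved by means of $Q_t$.
\medskip

Shu \cite{Shu} carried this scheme over to graphs. There $W_2$ is replaced by Marton's weak transport cost \cite{Mar,GRST}, and $Q_t$ by an infimal convolution over probability measures. He showed that one of the two resulting transport inequalities is equivalent to a modified log-Sobolev inequality, and he stressed how hard it is to verify it directly. The usual tools for doing so are log-Sobolev inequalities, curvature \cite{FS} and coupling \cite{Mar,Sam}. All of them use information on the transitions of a Markov process or on conditional laws.
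\medskip

In this paper we derive these inequalities from the location of the spectrum. A spectral gap gives exponential concentration, by a theorem of Gromov and Milman \cite{GM}, and in general nothing better. We require a little more. Given $\gamma>0$, we say that a non-negative self-adjoint operator $L$ satisfies $(S_\gamma)$ if
\begin{equation}\tag{$S_\gamma$}
\mathrm{spec}(L)=\{0<\lambda_1<\lambda_2<\cdots\}\qquad\text{with}\qquad\lambda_k\geq\gamma k\quad\text{for all }k.
\end{equation}
The sequence may be finite. \emph{Multiplicities are not counted}, so the condition does not see the dimension. It holds with $\gamma=1$ whenever $0$ is an eigenvalue and the spectrum consists of integers.
\medskip

Let $\mu$ be a probability measure on $M$ with a density that is positive and continuous on an open set of full $\mu$-measure. Let $L$ be the operator on $L^2(\mu)$ associated with the closure of the form $\cE(u,u)=\int|\nabla u|^2d\mu$, defined on bounded Lipschitz functions. For a smooth density $e^{-V}$, this is $-\Delta_M+\nabla V\cdot\nabla$. Our first main result is the following.

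\begin{The}\label{thm:M}
Assume that $L$ satisfies $(S_\gamma)$ and that its kernel consists of the constants. Then, for all bounded Lipschitz $f$,
\begin{equation}\label{tauM}
\int e^{\gamma Q_1f/8}\,d\mu\int e^{-\gamma f/8}\,d\mu\leq1 .
\end{equation}
Consequently, for all probability measures $\nu_1,\nu_2$ on $M$,
\[
W_2^2(\nu_1,\nu_2)\leq\frac{16}{\gamma}\big(H(\nu_1|\mu)+H(\nu_2|\mu)\big).
\]
\end{The}

Inequality \eqref{tauM} is Maurey's property $(\tau)$ \cite{Mau}. Since \eqref{T2} forces $c\geq2/\lambda_1$ \cite{OV}, the constant has the optimal order whenever $\gamma$ is comparable to $\lambda_1$. The theorem is not a case of the Otto-Villani theorem: we shall see measures with a fixed $\gamma$ and arbitrarily large log-Sobolev constants. We shall also see that it fails if $\gamma k$ is replaced by $\gamma k^a$ with $a<1$.
\medskip

We turn to discrete spaces. Let $X$ be a finite set with pseudo-distances $d_1,\dots,d_n$. For $x\in X$ and a probability measure $p$ on $X$, set
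\[
c(x,p)=\sum_{i=1}^n\Big(\int d_i(x,y)\,p(dy)\Big)^2,
\qquad
\tQ_1f(x)=\min_p\Big\{\int f\,dp+\frac12c(x,p)\Big\},
\]
and
\[
\tT(\nu_2|\nu_1)=\min\int c(x,p_x)\,\nu_1(dx),
\]
the last minimum being over the kernels $(p_x)$ with $\int p_x\,\nu_1(dx)=\nu_2$. The case of a graph with $n=1$ and $d_1$ the graph distance is that of \cite{Shu}. The case $X=X_1\times\dots\times X_n$ with $d_i(x,y)=\one_{x_i\neq y_i}$ gives Marton's cost. There
\[
d_T(x,A)=\min\{c(x,p)^{1/2}:p(A)=1\}
\]
is Talagrand's convex distance \cite{T95}.

The operator now acts on a finite-dimensional complex Hilbert space $\cH=\bigoplus_{x\in X}\cH_x$, on which functions on $X$ act by multiplication. Its locality is measured by two numbers, a range $\ell$ and a strength $\Delta$, defined in Section~\ref{sec:not}. No sign condition is put on its matrix entries. We write $\Pi$ for the orthogonal projection onto $\ker L$.

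\begin{The}\label{thm:X}
Let $L$ be an $(\ell,\Delta)$-local operator satisfying $(S_\gamma)$. Let $h\geq\Delta/\gamma$ be an upper bound for $d_1,\dots,d_n$, and set $C=8\ell h$. Then, for all $f\colon X\to\RR$,
\begin{equation}\label{op}
\big\|e^{\tQ_1f/(2C)}\,\Pi\,e^{-f/(2C)}\big\|\leq1 .
\end{equation}
If $\ker L$ is spanned by a unit vector $\psi$, then the measure $\mu(x)=\|\psi(x)\|^2$ satisfies
\begin{equation}\label{tauX}
\int e^{\tQ_1f/C}\,d\mu\int e^{-f/C}\,d\mu\leq1
\end{equation}
and, for all probability measures $\nu_1,\nu_2$ on $X$,
\begin{equation}\label{weak}
\tT(\nu_2|\nu_1)\leq2C\big(H(\nu_1|\mu)+H(\nu_2|\mu)\big).
\end{equation}
\end{The}

For Markov chains this gives both of the transport inequalities considered in \cite{Shu}.

\begin{Cor}\label{cor:graph}
Consider a continuous-time Markov chain on a finite connected graph, reversible with respect to $\mu$, whose rates $K(x,y)$ are positive exactly on the edges. Assume that $\sum_yK(x,y)\leq\Delta$ for all $x$, and that minus the generator satisfies $(S_\gamma)$. Then, for the graph distance,
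\[
\tT(\nu_2|\nu_1)\leq\frac{32\Delta}{\gamma}\big(H(\nu_1|\mu)+H(\nu_2|\mu)\big).
\]
\end{Cor}

The absence of a sign condition lets us reach measures defined by interference of amplitudes. Let $\cH=\cH_0\otimes\cH_1\otimes\dots\otimes\cH_n$ be finite-dimensional. At each site $i\geq1$, fix a measurement, that is, orthogonal projections $(E_i(s))_{s\in X_i}$ on $\cH_i$ that sum to the identity. The factor $\cH_0$ is not observed. The law of the outcomes in the state $\psi$ is
\[
\mu(x)=\|E_1(x_1)\cdots E_n(x_n)\psi\|^2 .
\]

\begin{Cor}\label{cor:q}
Let $P_1,\dots,P_m$ be commuting orthogonal projections whose common kernel is spanned by the unit vector $\psi$. Assume that $P_a$ acts only on $\cH_0$ and on a set $A_a$ of at most $\ell$ sites, and that each site lies in at most $\Delta$ of the sets $A_a$, with $\ell,\Delta\geq1$. Then $\mu$ satisfies Marton's inequality \eqref{weak} with $2C=16\ell\Delta$, and
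\begin{equation}\label{tal}
\mu(A)\int\exp\Big(\frac{d_T(x,A)^2}{16\,\ell\Delta}\Big)\,\mu(dx)\leq1
\end{equation}
for all non-empty $A\subset X$. This applies with $\ell=\Delta=2^k$ to the output of any depth $k$ circuit of two-site unitary gates acting on a pure product state.
\end{Cor}

For product measures these are the inequalities of Talagrand \cite{T95}, Marton \cite{Mar} and Dembo \cite{Dem}, up to the numerical constant. The corollary also covers topologically ordered states, such as the ground states of the models of Kitaev \cite{Kit} and Levin and Wen \cite{LW} on the sphere, measured in arbitrary local bases. The factor $\ell\Delta$ is optimal in general.

Earlier results on such states concern the Hamming distance. They include exponential concentration for gapped ground states \cite{KAAV} and a variance bound for shallow circuits \cite{DMRF}. The closest is due to Anshu and Metger \cite{AM}, who prove Gaussian concentration of the Hamming weight at scale $2^k\sqrt n$ and note that their argument extends to commuting projectors. Inequality \eqref{tal} has no factor $\sqrt n$. For instance, if the outcomes lie in $[0,1]$ and are arranged in a matrix, the operator norm of that matrix has Gaussian fluctuations of order at most $2^k$, whatever its size.
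\medskip

The proofs have two steps. We first write $\Pi$ as an average of the operators $e^{-zL}$, with respect to a \emph{probability} measure on a circle of complex times. We then show that each $e^{-zL}$ is a contraction between two weighted spaces, whose weights are linked by a Hamilton-Jacobi equation. The positivity in the first step is essential, because it puts exactly $1$ on the right of \eqref{tauM}. A larger constant would already follow from the integrability of $e^{\epsilon d^2}$, and would not give \eqref{T2}.

Several ingredients are classical. Bounding distances between sets through functions of the Laplacian goes back at least to Chung, Grigor'yan and Yau \cite{CGY}, and it also underlies \cite{KAAV,AM}. Entire functions vanishing on the spectrum are a standard tool in control theory \cite{FR}. The weighted estimate is a form of Davies' method \cite{Dav} and of the integrated maximum principle \cite{Gri}; see \cite{CS} for complex times and \cite{BHY} for graphs. Comparing a function with its minimum over a block, as we do in the discrete case, is borrowed from the entropy method \cite{BLM}. To our knowledge, the positive averaging formula and its use for transport inequalities are new.
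\medskip

Section~\ref{sec:pre} contains the notation, the averaging formula and a discrete Hamilton-Jacobi equation. The two theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:fun} derives functional inequalities and the two corollaries. Section~\ref{sec:ex} gives examples and shows the limits of the results.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}\label{sec:not}

Inner products are linear in the second variable. For $\phi\in\bigoplus_x\cH_x$, we denote by $\phi(x)$ its component in $\cH_x$.

\subsubsection*{Local operators}

Let $\ell,\Delta>0$. We say that $L$ is \emph{$(\ell,\Delta)$-local} if it is a finite sum $L=\sum_eL_e$ of non-negative operators, and if there are non-empty sets $B_e\subset X$ and weights $w_e\colon B_e\to[0,\infty)$ with the following properties. Here $\delta_i(e)$ is the diameter of $B_e$ for $d_i$.
\begin{description}
\item{(L1)} $L_e=\one_{B_e}L_e\one_{B_e}$.
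\item{(L2)} $\langle\phi,L_e\phi\rangle\leq\sum_{x\in B_e}w_e(x)\|\phi(x)\|^2$ for every $\phi$ that vanishes at some point of $B_e$.
\item{(L3)} $\sum_i\delta_i(e)\leq\ell$ for all $e$, and $\sum_{e:\,x\in B_e}w_e(x)\delta_i(e)\leq\Delta$ for all $x$ and $i$.
\end{description}
Given (L1), the choice $w_e=\|L_e\|$ always satisfies (L2).

\subsubsection*{Gradient}

For $f\colon X\to\RR$, we set
\[
|\tn f|(x)=\inf\Big\{|v|:\ v\in[0,\infty)^n,\ f(x)-f(y)\leq\sum_iv_id_i(x,y)\ \text{ for all }y\Big\},
\]
where $|v|$ is the Euclidean norm. For $n=1$ this is the gradient of \cite{Shu}. Suppose that $X\subset[0,1]^n$, that $d_i=\one_{x_i\neq y_i}$ and that $f$ is the restriction of a convex $1$-Lipschitz function on $\RR^n$. Then $|\tn f|\leq1$, as one sees by taking for $v_i$ the absolute values of the coordinates of a subgradient.

\subsection{An averaging formula for the projection $\Pi$}

Throughout the paper,
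\[
R=\frac{3.9}{\gamma},\qquad z_\theta=R(1+e^{i\theta}),\quad\theta\in[0,2\pi].
\]
The circle $(z_\theta)$ is tangent to the imaginary axis at $0$. We have $\re z_\theta>0$ for $\theta\neq\pi$, and
\begin{equation}\label{circle}
|z_\theta|^2=2R\re z_\theta .
\end{equation}

\begin{Pro}\label{pro:av}
If $L$ satisfies $(S_\gamma)$, there is a probability density $\rho$ on $[0,2\pi]$ such that, in the weak sense,
\[
\Pi=\int_0^{2\pi}e^{-z_\theta L}\rho(\theta)\,d\theta .
\]
\end{Pro}

\begin{proof}
Consider the entire function
\[
G(\lambda)=\prod_{k\geq1}\Big(1-\frac{\lambda^2}{\lambda_k^2}\Big)=\sum_{j\geq0}a_j\lambda^{2j}.
\]
Since $\lambda_k\geq\gamma k$, the number $|a_j|$ is at most the coefficient of $\lambda^{2j}$ in
\[
\prod_{k\geq1}\Big(1+\frac{\lambda^2}{\gamma^2k^2}\Big)=\frac{\sinh(\pi\lambda/\gamma)}{\pi\lambda/\gamma}.
\]
That is, $|a_j|\leq(\pi/\gamma)^{2j}/(2j+1)!$. Set $b_j=(2j)!\,a_jR^{-2j}$ and $q=(\pi/3.9)^2<0.65$. Then $b_0=1$ and $|b_j|\leq q^j/(2j+1)$, so that
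\[
2\sum_{j\geq1}|b_j|\leq\frac{2q}{3}+\frac{2q^2}{5(1-q)}<0.92 .
\]
Hence
\[
\rho(\theta)=\frac1{2\pi}\Big(1+2\sum_{j\geq1}b_j\cos(2j\theta)\Big)
\]
is a probability density. For an integer $m\geq0$, the integral $\int e^{im\theta}\rho(\theta)\,d\theta$ equals $b_j$ if $m=2j$, and it vanishes if $m$ is odd. Expanding the exponential, we obtain
\[
\int_0^{2\pi}e^{-\lambda z_\theta}\rho(\theta)\,d\theta
=e^{-R\lambda}\sum_{j\geq0}\frac{(R\lambda)^{2j}}{(2j)!}\,b_j=e^{-R\lambda}G(\lambda).
\]
The right-hand side is $1$ at $\lambda=0$ and $0$ at every $\lambda_k$. Since $|e^{-\lambda z_\theta}|\leq1$ for $\lambda\geq0$, the spectral theorem and Fubini's theorem conclude the proof.
\end{proof}

We shall use \eqref{circle} through the following inequality.

\begin{Lem}\label{lem:sq}
Let $z=z_\theta$ with $\theta\neq\pi$. For all vectors $U,V$ of a complex Hilbert space,
\[
-\re\big(z\langle U+V,U-V\rangle\big)\leq2R\|V\|^2 .
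\]
\end{Lem}

\begin{proof}
Write $z=a+ib$ with $a>0$. We have $\langle U+V,U-V\rangle=\|U\|^2-\|V\|^2+2i\im\langle V,U\rangle$. The left-hand side is therefore at most
\[
-a\|U\|^2+2|b|\,\|U\|\|V\|+a\|V\|^2\leq\Big(a+\frac{b^2}{a}\Big)\|V\|^2 ,
\]
and $a+b^2/a=2R$ by \eqref{circle}.
\end{proof}

\subsection{A Hamilton-Jacobi equation on $X$}

We need an evolution that joins $f$ to $\tQ_1f$ and has bounded slopes. Let $h$ be an upper bound for $d_1,\dots,d_n$. For $t\geq0$, define
\begin{equation}\label{St}
S_tf(x)=\max_{v\in[0,h]^n}\Big\{\min_{y\in X}\Big[f(y)+\sum_iv_id_i(x,y)\Big]-\frac t2|v|^2\Big\}.
\end{equation}
The next lemma adapts the main theorem of \cite{Shu} to several distances.

\begin{Lem}\label{lem:HJ}
We have $S_0f\leq f$ and $S_1f=\tQ_1f$, and $t\mapsto S_tf(x)$ is Lipschitz. Moreover, if $v$ is a maximizer in \eqref{St} at $(t,x)$, then
\begin{description}
\item{(i)} $S_tf(x)-S_tf(y)\leq\sum_iv_id_i(x,y)$ for all $y\in X$;
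\item{(ii)} $\partial_tS_tf(x)=-\frac12|v|^2$ if $t>0$ and the derivative exists.
\end{description}
\end{Lem}

\begin{proof}
Taking $y=x$ gives $S_0f\leq f$. As a function of $t$, $S_tf(x)$ is a maximum of affine functions with slopes in $[-nh^2/2,0]$, so it is Lipschitz.

The minimum over $y$ equals the minimum over probability measures $p$ of $\int f\,dp+\sum_iv_iu_i$, where $u_i=\int d_i(x,y)\,p(dy)$. The resulting expression is affine in $p$ and concave in $v$, so the minimax theorem applies. Since $u_i\in[0,h]$, we have $\max_{0\leq s\leq h}(su_i-s^2/2)=u_i^2/2$. This proves that $S_1f=\tQ_1f$.

For (i), use the same $v$ in the definition of $S_tf(y)$ and apply the triangle inequality for each $d_i$. For (ii), use the same $v$ at time $s$. This gives $S_sf(x)\geq S_tf(x)-\frac12(s-t)|v|^2$ for all $s\geq0$, with equality at $s=t$.
\end{proof}

\section{Complex times: proof of Theorems \ref{thm:M} and \ref{thm:X}}\label{sec:proof}

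In both proofs we fix $z=z_\theta$ with $\theta\neq\pi$, a vector $\phi$, and real weights $(F_t)_{0\leq t\leq1}$ to be specified. We set
\[
\xi_t=e^{F_t}e^{-tzL}\phi,\qquad N(t)=\|\xi_t\|^2 .
\]
The aim is to show that $N$ is non-increasing. Since $\phi$ is arbitrary, this means that $\|e^{F_1}e^{-zL}e^{-F_0}\|\leq1$. Averaging over $\theta$ with Proposition~\ref{pro:av} then gives
\begin{equation}\label{goal}
\|e^{F_1}\,\Pi\,e^{-F_0}\|\leq1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:M}]
We first recall two standard facts. The form $\cE$ is closable, because the density is locally bounded above and below on an open set of full $\mu$-measure. Multiplication by a bounded Lipschitz function preserves the domain of its closure, and the Leibniz rule holds there.

Let $f$ be bounded and Lipschitz, and put $Q_0f=f$. The function $(t,x)\mapsto Q_tf(x)$ is bounded and Lipschitz on $[0,1]\times M$. It satisfies
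\[
Q_{t+s}f(\exp_x(sw))\leq Q_tf(x)+\frac s2|w|^2
\]
for all $s>0$ and all tangent vectors $w$ at $x$. At a point of differentiability, take $w=\nabla Q_tf(x)$ and let $s\to0$. By Rademacher's theorem,
\[
\partial_tQ_tf+\tfrac12|\nabla Q_tf|^2\leq0\qquad\text{almost everywhere.}
\]
Let $C=8/\gamma$ and $F_t=Q_tf/(2C)$. Since $C\geq2R$, we get
\begin{equation}\label{HJF}
\partial_tF_t+2R|\nabla F_t|^2\leq0\qquad\text{almost everywhere.}
\end{equation}

As $\re z>0$, the map $t\mapsto e^{-tzL}\phi$ is continuous on $[0,1]$. On $(0,1]$ it is of class $\mathcal C^1$ and takes its values in the domain of $L$. Hence $N$ is continuous on $[0,1]$ and locally Lipschitz on $(0,1]$. For almost every $t$, omitting this index,
\[
\tfrac12N'=\int(\partial_tF)\,|\xi|^2\,d\mu-\re\big(z\,\cE(e^F\xi,e^{-F}\xi)\big).
\]
By the Leibniz rule,
\[
\cE(e^F\xi,e^{-F}\xi)=\int\langle\nabla\xi+\xi\nabla F,\ \nabla\xi-\xi\nabla F\rangle\,d\mu .
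\]
Lemma~\ref{lem:sq} and \eqref{HJF} yield
\[
\tfrac12N'\leq\int\big(\partial_tF+2R|\nabla F|^2\big)|\xi|^2\,d\mu\leq0 .
\]
So \eqref{goal} holds. Here $\Pi u=\int u\,d\mu$, and the operator in \eqref{goal} has rank one. Its norm is $\|e^{F_1}\|_{L^2(\mu)}\|e^{-F_0}\|_{L^2(\mu)}$, which proves \eqref{tauM}.

Now apply the inequality $\int g\,d\nu\leq H(\nu|\mu)+\log\int e^g\,d\mu$ to $(g,\nu)=(Q_1f/C,\nu_1)$ and to $(g,\nu)=(-f/C,\nu_2)$. Adding the two and using \eqref{tauM}, we find
\begin{equation}\label{dual}
\int Q_1f\,d\nu_1-\int f\,d\nu_2\leq C\big(H(\nu_1|\mu)+H(\nu_2|\mu)\big).
\end{equation}
By Kantorovich duality \cite[Theorem 5.10]{Vil}, the supremum of the left-hand side over bounded Lipschitz $f$ is $\frac12W_2^2(\nu_1,\nu_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:X}]
Take $F_t=S_tf/(2C)$. The function $N$ is Lipschitz. Fix $t>0$ at which all the functions $t\mapsto F_t(x)$ are differentiable, and omit this index. For each $x$, let $v(x)$ be a maximizer in \eqref{St}. By Lemma~\ref{lem:HJ}(ii),
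\begin{equation}\label{Nprime}
\tfrac12N'=-\frac1{4C}\sum_x|v(x)|^2\|\xi(x)\|^2-\sum_e\re\big(z\langle e^F\xi,L_ee^{-F}\xi\rangle\big).
\end{equation}

Fix $e$. Let $g_e=F-\min_{B_e}F$ on $B_e$, and $g_e=0$ elsewhere. By (L1),
\[
\langle e^F\xi,L_ee^{-F}\xi\rangle=\langle e^{g_e}\xi,L_ee^{-g_e}\xi\rangle=\langle U+V,U-V\rangle,
\]
where $U=L_e^{1/2}\cosh(g_e)\xi$ and $V=L_e^{1/2}\sinh(g_e)\xi$. The vector $\sinh(g_e)\xi$ vanishes at a point of $B_e$. Lemma~\ref{lem:sq} and (L2) therefore give
\begin{equation}\label{term}
-\re\big(z\langle e^F\xi,L_ee^{-F}\xi\rangle\big)\leq2R\sum_{x\in B_e}w_e(x)\sinh^2(g_e(x))\,\|\xi(x)\|^2 .
\end{equation}

Only the slopes at the point $x$ itself are needed to bound $g_e(x)$. Indeed, by Lemma~\ref{lem:HJ}(i) and (L3), for $x\in B_e$,
\[
0\leq g_e(x)\leq\frac1{2C}\sum_iv_i(x)\delta_i(e)\leq\frac{h\ell}{2C}=\frac1{16}.
\]
On $[0,\frac1{16}]$ we have $\sinh^2s\leq1.01\,s^2$. By the Cauchy-Schwarz inequality,
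\[
\sinh^2(g_e(x))\leq\frac{1.01\,\ell}{4C^2}\sum_iv_i(x)^2\delta_i(e).
\]
Insert this in \eqref{term}, sum over $e$ and use the second part of (L3). Then \eqref{Nprime} becomes
\[
\tfrac12N'\leq\frac{2.02\,R\ell\Delta-C}{4C^2}\sum_x|v(x)|^2\|\xi(x)\|^2 .
\]
The right-hand side is non-positive, since $2.02\,R\ell\Delta\leq8\ell\Delta/\gamma\leq C$. Thus \eqref{goal} holds. As $S_1f=\tQ_1f$ and $S_0f\leq f$, this implies \eqref{op}.

If $\ker L=\CC\psi$, the norm in \eqref{op} equals $\|e^{\tQ_1f/(2C)}\psi\|\,\|e^{-f/(2C)}\psi\|$, which proves \eqref{tauX}. As before, \eqref{tauX} implies \eqref{dual} with $\tQ_1$ in place of $Q_1$. It remains to use the duality formula of \cite{GRST}. On a finite set it follows directly from the minimax theorem:
\begin{align*}
\tfrac12\tT(\nu_2|\nu_1)
&=\min_{(p_x)}\ \sup_f\Big\{\int\Big[\tfrac12c(x,p_x)+\int f\,dp_x\Big]\nu_1(dx)-\int f\,d\nu_2\Big\}\\
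&=\sup_f\Big\{\int\tQ_1f\,d\nu_1-\int f\,d\nu_2\Big\},
\end{align*}
where the minimum now runs over all kernels. This proves \eqref{weak}.
\end{proof}

\section{Functional inequalities}\label{sec:fun}

\subsection{Convex distance, concentration and modified log-Sobolev inequality}

The following deductions are standard, see \cite{Mau,GRST,Shu}. We include them to record the constants.

\begin{Pro}\label{pro:fun}
Under the assumptions of Theorem \ref{thm:X}, with $\ker L=\CC\psi$, the following hold.
\begin{description}
\item{(i)} For all non-empty $A\subset X$, $\ \mu(A)\int e^{d_T(x,A)^2/(2C)}\mu(dx)\leq1$.
\item{(ii)} If $|\tn f|\leq1$ everywhere, then $\int e^{\lambda(f-\int f d\mu)}d\mu\leq e^{C\lambda^2/2}$ for all $\lambda\in\RR$. In particular $\var_\mu(f)\leq C$ and, for $r\geq0$,
\[
\mu\Big(\Big|f-\int f\,d\mu\Big|\geq r\Big)\leq2e^{-r^2/(2C)}.
\]
\item{(iii)} For all $f$ with finite gradient, $\ \ent_\mu(e^f)\leq2C\int|\tn f|^2e^f\,d\mu$.
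\end{description}
\end{Pro}

\begin{proof}
For (i), apply \eqref{tauX} to $f=s\one_{A^c}$. As $s\to\infty$, $\tQ_1f$ increases to $\frac12d_T(\cdot,A)^2$.

For the other two items, note that the Cauchy-Schwarz inequality gives
\begin{equation}\label{slope}
f(x)-\int f\,dp\leq|\tn f|(x)\,c(x,p)^{1/2}
\end{equation}
for all $x$ and $p$. If $|\tn f|\leq1$, it follows that $\tQ_1(sf)\geq sf-s^2/2$ for $s\geq0$. With $s=C\lambda$ and $\lambda\geq0$, inequality \eqref{tauX} yields
\[
\int e^{\lambda f}d\mu\int e^{-\lambda f}d\mu\leq e^{C\lambda^2/2}.
\]
Applying Jensen's inequality to either factor proves (ii).

For (iii), we may assume that $\nu=e^f\mu$ is a probability measure. Then $\int f\,d\mu\leq0$. By \eqref{slope} and \eqref{weak},
\[
H(\nu|\mu)\leq\int f\,d\nu-\int f\,d\mu
\leq\Big(\tT(\mu|\nu)\int|\tn f|^2d\nu\Big)^{1/2}
\leq\Big(2C\,H(\nu|\mu)\int|\tn f|^2d\nu\Big)^{1/2}.
\]
Since $H(\nu|\mu)=\ent_\mu(e^f)$, the result follows.
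\end{proof}

For $n=1$, item (iii) is the modified log-Sobolev inequality of \cite{Shu}, where it is shown to be equivalent to the hypercontractivity of the weak infimal convolution. So this property, too, follows from the spectrum.

\subsection{Markov chains: proof of Corollary \ref{cor:graph}}

Let $\cH_x=\CC$ for every vertex $x$. For an edge $e=\{x,y\}$, let $B_e=e$ and define $L_e$ by
\[
\langle\phi,L_e\phi\rangle=\mu(x)K(x,y)\Big|\frac{\phi(x)}{\sqrt{\mu(x)}}-\frac{\phi(y)}{\sqrt{\mu(y)}}\Big|^2 .
\]
The operator $L=\sum_eL_e$ is unitarily equivalent to minus the generator, and its kernel is spanned by $\sqrt\mu$. By reversibility, (L2) holds with $w_e(x)=K(x,y)$ and $w_e(y)=K(y,x)$. Hence $L$ is $(1,\Delta)$-local.

It remains to bound the diameter $D$ of the graph. If $d(x,y)=j$, the entry $L^k(x,y)$ vanishes for $k<j$. It does not vanish for $k=j$, because all geodesics contribute with the same sign. So $I,L,\dots,L^D$ are linearly independent, and $L$ has at least $D$ distinct positive eigenvalues. These are at most $2\Delta$, so $(S_\gamma)$ gives $D\leq2\Delta/\gamma$. Theorem~\ref{thm:X} applies with $h=2\Delta/\gamma$ and $C=16\Delta/\gamma$. \qed

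\subsection{Commuting projections: proof of Corollary \ref{cor:q}}

Let $X=X_1\times\dots\times X_n$ and $d_i=\one_{x_i\neq y_i}$. Let $\cH_x$ be the range of $E_1(x_1)\cdots E_n(x_n)$, and $L=\sum_aP_a$. Since the projections commute, the spectrum of $L$ consists of integers. Thus $(S_1)$ holds, and $\ker L=\CC\psi$.

For each $a$, partition $X$ into the fibres obtained by fixing the coordinates outside $A_a$. The operator $P_a$ commutes with $\one_B$ for each such fibre $B$. Hence
\[
L=\sum_{e=(a,B)}L_e,\qquad L_e=\one_BP_a\one_B\geq0,\qquad B_e=B .
\]
We may take $w_e=1$, and we have $\delta_i(e)\leq\one_{i\in A_a}$. A point of $X$ lies in exactly one fibre for each $a$, so $L$ is $(\ell,\Delta)$-local. Theorem~\ref{thm:X} applies with $h=\Delta$ and $C=8\ell\Delta$. Proposition~\ref{pro:fun}(i) then gives \eqref{tal}.

Finally, let $\psi=W(\bigotimes_j\omega_j)$, where the $\omega_j$ are unit vectors and $W$ consists of $k$ layers of unitary gates on disjoint pairs of sites. Any unmeasured sites are placed in $\cH_0$. Let $\pi_j$ be the projection onto $\omega_j^\perp$ at site $j$, and $P_j=W\pi_jW^*$. These projections commute, and their common kernel is $\CC\psi$. Each layer at most doubles a light cone, whether it is followed forwards or backwards. So each $P_j$ acts on at most $2^k$ sites, and each site is involved in at most $2^k$ of them. \qed

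\begin{Rem}
If the common kernel has dimension greater than one, concentration can fail, as it does for a superposition of $0\cdots0$ and $1\cdots1$. Inequality \eqref{op} remains valid. With $f=s\one_{A^c}$ and $s\to\infty$, it shows that
\[
\|\one_{A'}\,\Pi\,\one_A\|\leq e^{-r^2/(32\ell\Delta)}
\]
whenever $d_T(x,A)\geq r$ for all $x\in A'$.
\end{Rem}

\section{Examples}\label{sec:ex}

\subsubsection*{Dirichlet distributions: transport without log-Sobolev}

Let $a_1,\dots,a_m>0$ with $m\geq2$, and $\sigma=\sum_ia_i$. Let $\mu$ be the Dirichlet distribution with these parameters on the simplex of probability vectors $p$. We identify $p$ with the point $x=(\sqrt{p_1},\dots,\sqrt{p_m})$ of the unit sphere. The distance is then $d(p,p')=\arccos\sum_i\sqrt{p_ip_i'}$, which is half the Fisher-Rao distance. The density of $\mu$ is proportional to $\prod_ix_i^{2a_i-1}$ on the open positive orthant.

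If $P$ is a polynomial in $p$ and $u$ is Lipschitz on the sphere, integration by parts gives $\cE(u,P)=\int\bar u\,LP\,d\mu$, where
\[
LP=-4\sum_{i,j}p_i(\delta_{ij}-p_j)\partial_i\partial_jP-4\sum_i(a_i-\sigma p_i)\partial_iP .
\]
There is no boundary term, since the flux through $\{x_i=\epsilon\}$ is $O(\epsilon^{2a_i})$. On polynomials of degree $k$, the operator $L$ acts as multiplication by $4k(k-1+\sigma)$, up to terms of lower degree. It is symmetric and polynomials are dense in $L^2(\mu)$. Hence the orthogonal polynomials form a complete system of eigenfunctions, the kernel consists of the constants, and
\[
\lambda_k=4k(k-1+\sigma)\geq4\sigma k .
\]
Theorem~\ref{thm:M} gives, for all $m$ and all values of the parameters,
\[
W_2^2(\nu_1,\nu_2)\leq\frac4\sigma\big(H(\nu_1|\mu)+H(\nu_2|\mu)\big).
\]
The order $1/\sigma$ is optimal, because $\lambda_1=4\sigma$.

On the other hand, the log-Sobolev constant is not bounded in terms of $\sigma$, as is known from the work of Stannat \cite{Sta}. To see it, fix $\sigma$, let $a_1=\epsilon\to0$ and take $u=p_1$. Then
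\[
\int u\,d\mu=\frac\epsilon\sigma,\qquad\int u^2d\mu=\frac{\epsilon(1+\epsilon)}{\sigma(1+\sigma)},\qquad\cE(u,u)\leq\frac{4\epsilon}\sigma .
\]
Since $u^2\log u^2\geq-u$, the entropy $\ent_\mu(u^2)$ is at least of order $\epsilon\log(1/\epsilon)$. The ratio $\ent_\mu(u^2)/\cE(u,u)$ tends to infinity. A first example separating \eqref{T2} from the log-Sobolev inequality was given by Cattiaux and Guillin \cite{CG}.

\subsubsection*{Linear growth is the critical rate}

Let $1<r<2$ and $V(x)=(1+x^2)^{r/2}$ on $\RR$, and let $\mu$ be proportional to $e^{-V}dx$. The tails of $\mu$ are heavier than Gaussian, so \eqref{T2} fails for every $c$.

The operator $L$ is unitarily equivalent to $-d^2/dx^2+\frac14V'^2-\frac12V''$, whose potential is at least $c_1|x|^{2r-2}-c_2$ for some $c_1,c_2>0$. Imposing Neumann conditions at the integers can only lower the eigenvalues. For $E\geq1$, only $O(E^{1/(2r-2)})$ unit intervals then carry an eigenvalue below $E$, and each carries $O(E^{1/2})$ of them. Thus $L$ has $O(E^{r/(2r-2)})$ eigenvalues below $E$, and $\lambda_k\geq\gamma k^{2-2/r}$ for some $\gamma>0$. The exponent $2-2/r$ takes every value in $(0,1)$. So no power smaller than $1$ is sufficient in Theorem~\ref{thm:M}.

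\subsubsection*{The factor $\ell\Delta$ is needed}

Let $k\geq3$ be odd and $N\geq k^2$. We take $N$ unobserved qubits, and $n=N^k$ observed qubits indexed by the tuples $a\in\{1,\dots,N\}^k$. For $s\in\{0,1\}^N$, set $x_a(s)=s_{a_1}+\dots+s_{a_k}\bmod2$, and let
\[
\psi=2^{-N/2}\sum_s|s\rangle\otimes|x(s)\rangle .
\]
This vector spans the common kernel of the following commuting projections.
\begin{itemize}
\item For each $a$, the projection onto the configurations that violate the relation defining $x_a$.
\item For each $j$, the projection $\frac12(I-T_j)$, where $T_j$ flips $s_j$ together with every $x_a$ such that $j$ occurs an odd number of times in $a$.
\end{itemize}
Corollary~\ref{cor:q} applies with $\ell=kn/N$ and $\Delta=k+1$. The law $\mu$ of the outcomes in the standard basis is that of $x(s)$, for uniform $s$.

If $s$ and $s'$ differ in $w$ places, the Hamming distance between $x(s)$ and $x(s')$ equals
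\[
\frac n2\Big(1-\Big(1-\frac{2w}N\Big)^k\Big).
\]
This increases with $w$, because $k$ is odd. For $w\leq\sqrt N$ we have $kw/N\leq1$, so it is at least $\frac n2(1-e^{-2kw/N})\geq0.4\,\ell w$. The distance is therefore always at least $0.4\,\ell\min(w,\sqrt N)$.

Let $g(s)$ be the number $\sum_js_j-N/2$, truncated to the interval $[-\sqrt N/2,\sqrt N/2]$. By the above, $f(x(s))=0.4\,\ell g(s)$ defines a function on the support of $\mu$ that is $1$-Lipschitz for the Hamming distance. Extend it to a $1$-Lipschitz function on $\{0,1\}^n$, so that $|\tn f|\leq\sqrt n$. By the central limit theorem, $\var(g)\geq c_0N$ with $c_0>0$ universal. Hence
\[
\var_\mu(f)\geq0.16\,c_0\,\ell^2N=0.16\,c_0\,\ell kn .
\]
By the proof of Proposition~\ref{pro:fun}(ii), any constant $C$ for which \eqref{tauX} holds satisfies $\var_\mu(f)\leq Cn$. Thus $C\geq0.12\,c_0\,\ell\Delta$ for this family of states.

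\subsubsection*{Limits of the criterion}

Condition $(S_\gamma)$ is sufficient but not necessary, and it is not stable under perturbations that split multiple eigenvalues. In particular, we prove nothing for gapped Hamiltonians with non-commuting terms and a generic spectrum. Gaussian concentration for two-dimensional tensor network states, asked for in \cite{AM}, is not settled by our results.

\end{document}
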